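# Endpoint Bochner–Riesz theory without symmetry: the radial multiplier conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sikora and Tao proved the Bochner–Riesz conjecture for cylindrically symmetric functions. We characterize all radial Fourier multipliers of $L^p(\mathbb R^n)$ for $n\ge2$ and $1<p<2n/(n+1)$, with no symmetry assumption on the functions and no loss of regularity. In particular, a radial multiplier supported in an annulus is bounded on $L^p$ exactly when its kernel lies in $L^p$. The proof removes the $\varepsilon$-loss from known estimates for the wave equation. For $n=2$, and for $p<2(n+1)/(n+3)$ in every dimension, it uses only refereed results. The remaining range uses the local smoothing and cone square function theorems of two 2026 preprints.

## 1. Introduction

### Previous results

Sikora and Tao [ST] proved that $(1-|\xi|^2)_+^\delta$, $\delta>0$, is bounded on cylindrically symmetric functions in $L^p(\mathbb R^n)$ throughout the conjectured range. The symmetry assumption has since been removed. The Bochner–Riesz conjecture follows from the local smoothing conjecture, proved by Guth, Wang and Zhang [GWZ] for $n=2$ and in a manuscript of OpenAI [O] for all $n$ (see the exposition [W]). Temur [Te] deduced the cone square function estimate in all dimensions from [O].

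These wave estimates lose a small power or a logarithm of the frequency, so they do not decide which radial multipliers are bounded. The *radial multiplier conjecture* asserts that for $1<p<2n/(n+1)$ it suffices to test on the dilates of one Schwartz function. To my knowledge, the best previous results are the following.

- Garrigós and Seeger [GS] proved it for multipliers acting on radial functions.
- Heo, Nazarov and Seeger [HNS1, HNS2] proved it for $n\ge4$ and $p<2(n-1)/(n+1)$.
- For multipliers supported in an annulus, Cladek [Cl] proved it for $n=4$, $p<36/29$. She also proved a restricted strong type version for $n=3$, $p<13/12$.

I know of no previous such characterization in the plane for any $1<p<2$.

### New results

Write $D=-i\nabla$ and $U(t)=e^{-it|D|}$. Fix a real radial $\alpha\in C_c^\infty(\{1/2<|\xi|<2\})$ with $\sum_j\alpha(2^{-j}\xi)=1$ for $\xi\neq0$.

**Theorem 1.** *Let $n\ge2$ and $1<p<2n/(n+1)$. Then*
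$$
\Big\|\int_1^\infty t^{\frac{n-1}2}U(\pm t)\alpha(D)h(\cdot,t)\,dt\Big\|_p^p\lesssim\int_1^\infty\|h(\cdot,t)\|_p^p\,t^{n-1}dt. \tag{1.1}
$$

**Corollary 2.** *Let $n$ and $p$ be as in Theorem 1, and put $\delta(p)=n/p-(n+1)/2$.*

*(a) For bounded radial $m$, a fixed Schwartz function $\phi\ne0$, and $p\le s\le\infty$,*
$$\|m(D)\|_{L^p\to L^{p,s}}\approx\sup_{t>0}t^{n/p}\|m(D)[\phi(t\cdot)]\|_{L^{p,s}}.$$
*If $m$ is supported in $\{1/2\le|\xi|\le2\}$, both sides are comparable to $\|\check m\|_{L^{p,s}}$.*

*(b) The multipliers $(1-|\xi|^2)_+^{\delta(p)}$ on $\mathbb R^n$ and $(1-|\xi|^2/\tau^2)_+^{\delta(p)}$ on $\mathbb R^{n+1}$ are of weak type $(p,p)$.*

*(c) For $R\geq1$, local smoothing at frequency $R$ holds without loss:*
$$\|U(t)\alpha(D/R)g\|_{L^{p'}(\mathbb R^n\times[1,2])}\lesssim R^{\delta(p)}\|g\|_{p'}.$$

By interpolation and duality, (a) contains the Sikora–Tao theorem. The range in (a) cannot be extended to any $p\ge2n/(n+1)$. For those $p$ the Fourier transform of spherical measure is not in $L^{p'}$, so $\|\check m\|_p$ does not even control $\|m\|_\infty$.

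### Results used

Fix a smooth radial $\beta$ with $0\le\beta\le1$, equal to $1$ on $\{1/2\le|\xi|\le2\}$ and supported in $\{1/4<|\xi|<4\}$. Put
$$q_*=\frac{2(n+1)}{n-1},\qquad p_*=q_*'=\frac{2(n+1)}{n+3},\qquad q_n=\frac{2n}{n-1}.$$
Let $R=\sigma^2\ge1$. Let $F_\theta$ have Fourier support in the sector
$$\{(\xi,\tau):|\xi|\approx1,\ |\xi/|\xi|-\omega_\theta|\lesssim\sigma^{-1},\ |\tau-|\xi||\lesssim R^{-1}\},$$
where the $\omega_\theta\in S^{n-1}$ are $\sigma^{-1}$-separated. We use the following estimates, for every $\varepsilon>0$:
$$\Big\|\sum F_\theta\Big\|_{q_*}\lesssim\sigma^{2/q_*+\varepsilon}\Big(\sum\|F_\theta\|_{q_*}^{q_*}\Big)^{1/q_*},\tag{Dec}$$
$$\Big\|\sum F_\theta\Big\|_{q_n}\lesssim R^\varepsilon\Big\|\Big(\sum|F_\theta|^2\Big)^{1/2}\Big\|_{q_n},\tag{SF}$$
$$\|\beta(D)U(-t)g\|_{L^q(\mathbb R^n\times[R,2R])}\lesssim R^{(n-1)(\frac12-\frac1q)+\varepsilon}\|g\|_q,\qquad q\in\{q_*,q_n\}.\tag{LS}$$

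Estimate (Dec) is the cone decoupling theorem of Bourgain and Demeter [BD] followed by Hölder's inequality. It gives (LS) at $q_*$. For $n=2$, (SF) and (LS) at $q_n$ are in [GWZ]. For $n\ge3$ they are [Te, Theorem 1] and [O, Theorem 1.2], respectively.

We also use Córdoba's theorem [Co]: the planar maximal operator over rectangles of fixed dimensions and eccentricity $N\geq 2$ has $L^2$ norm $O((\log N)^C)$.

We prove (1.1) for $1<p<q'$, separately for $q=q_*$ and $q=q_n$. **The preprints [O, Te] are needed only when $n\ge3$ and $p\ge p_*$**, and only through (SF) and (LS). Without them we still obtain $p<4/3$ for $n=2,3$, and $p<10/7$ for $n=4$. This already improves the previous range in every dimension.

### Method

The main new steps are Propositions 5 and 6. The first shows that a one-dimensional family of spheres has few places of tangency between distant members. The second deletes those places at every scale, with summable $L^1$ errors and no growth of the $L^2$ norm. The estimates with an $\varepsilon$-loss then cost only a small power of the density of the family, and that cost can be absorbed.

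The density decomposition is from [HNS1]. Lemma 4 uses the high–low method of Guth, Solomon and Wang, which Maldague and Ortiz [MO] applied to tangencies. Section 5 uses far-field asymptotics, as in Tao [Ta], and a stopping argument from the theory of tent spaces of Coifman, Meyer and Stein.

Throughout, exponents denoted $C$ and $c$ are positive and depend only on $n$. The number $N$ is arbitrarily large. Implicit constants may depend on $n,p,\varepsilon,N$ and the cutoffs.

## 2. Wave packets

For $z=(y,t)$ put $f_z=U(t)\alpha(D)\delta_y$. For $t\ge1$ put $F_z=t^{(n-1)/2}f_z$. Stationary phase gives
$$|F_z(x)|\lesssim(1+||x-y|-t|)^{-N},\qquad\|F_z\|_1\lesssim t^{n-1}.\tag{2.1}$$
The *mass* of a finite set $E\subset\{t\geq1\}$ is $M(E)=\sum_{z\in E}t^{n-1}$. We write $X-t_0$ for $X-(0,t_0)$.

### Tiles

Fix a scale $R=\sigma^2$. A *tile* is a pair $(x,\omega)\in\mathbb R^n\times S^{n-1}$. Norms of functions on tiles are taken with respect to
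$$d\mu=\sigma^{1-n}dx\,d\omega.$$
For $K\ge1$ define
$$\pi_\omega(y,t)=y+t\omega,\qquad P_\omega(K)=\{v:|v\cdot\omega|\le K^2,\ |v|\le K\sigma\}.$$
We have $P_\omega(K)+P_\omega(K')\subset P_\omega(K+K')$. If $|\nu-\omega|\le K/\sigma$ and $|t|\le R$, then
$$P_\nu(K)\subset P_\omega(2K),\qquad t(\nu-\omega)\in P_\omega(K).\tag{2.2}$$

The set of tiles of a point $z$ is
$$T_{R,K}(z)=\{(x,\omega):\ x\in\pi_\nu z+P_\nu(K)\text{ for some }\nu\in S^{n-1}\text{ with }|\nu-\omega|\le K/\sigma\}.$$
We call $\nu$ a *witness*, and put $T_{R,K}(X)=\bigcup_{z\in X}T_{R,K}(z)$. If $|t|\le R$, every tile of $z$ satisfies $x\in\pi_\omega z+P_\omega(3K)$. In that case $\mu(T_{R,K}(z))\lesssim K^C$.

For general $t$, let $V$ be a cap of radius at least $\sigma/(R+|t|)$. Then
$$\mu\{\text{tiles of }z\text{ with a witness in }V\}\lesssim K^C(1+|t|/R)^{n-1}|V|.\tag{2.3}$$
Indeed, if $V$ has exactly that radius and centre $\nu_0$, these tiles satisfy $x\in\pi_{\nu_0}z+P_{\nu_0}(3K)$ and $|\omega-\nu_0|\le2K/\sigma$. They therefore have measure $O(K^C\sigma^{1-n})$. Larger caps are handled by covering.

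### The wave packet transform

Let $\chi\ge0$ be an even bump function supported in $[-1,1]$. Put $\chi_\omega(\xi)=c_\sigma\chi(\sigma|\xi/|\xi|-\omega|)$, where $c_\sigma\approx1$ is chosen so that $\sigma^{n-1}\int\chi_\omega^2\,d\omega=1$. Define
$$Wg(x,\omega)=\sigma^{n-1}(\beta\chi_\omega)(D)g(x),\qquad\varphi_{x,\omega}=\sigma^{n-1}(\beta\chi_\omega)(D)\delta_x.$$
Then $W^*b=\int b(x,\omega)\varphi_{x,\omega}\,d\mu$ and $W^*W=\beta(D)^2$. In particular,
$$\|W\|_{2\to2}\le1,\qquad\alpha(D)W^*W=\alpha(D).\tag{2.4}$$

We recall the standard kernel bound. Let $m$ be supported where $|\xi|\approx1$ and $|\xi/|\xi|-\nu|\lesssim1/\sigma_1$. Suppose that $m$ is bounded, that each derivative along $\nu$ costs $O(1)$, and that each derivative along $\nu^\perp$ costs $O(\sigma_1)$. For $|t|\le\sigma_1^2$, the symbol $me^{-it(|\xi|-\xi\cdot\nu)}$ has the same properties. Integration by parts gives
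$$|U(t)m(D)\delta_x(x+t\nu+v)|\lesssim\sigma_1^{1-n}(1+|v\cdot\nu|+|v|/\sigma_1)^{-N}.\tag{2.5}$$
For larger $|t|$ the same bound holds with an extra factor $(|t|/\sigma_1^2)^{O(N)}$.

**Lemma 3.** *Let $W,W'$ be the transforms at scales $R=\sigma^2$ and $R'=\sigma'^2$.*

*(a) We have*
$$\|U(t_0)W'^*b\|_1+\sigma^{n-1}\|WU(t_0)W'^*b\|_1\lesssim(R+R'+|t_0|)^{\frac{n-1}2}\|b\|_1.$$

*(b) Suppose that $R'\le R$, $t_0\ge-R$, and $C_0K'\le K\le\sigma$, where $C_0=C_0(n)$ is large. Let $X\subset\{|t-t_0|\le R'\}$, and let $b$ be supported in $T_{R',K'}(X-t_0)$. Then*
$$\sigma^{n-1}\|WU(t_0)W'^*b\|_{L^1(T_{R,K}(X)^c)}\lesssim K'^{-N}(R+|t_0|)^{\frac{n-1}2}\|b\|_1.$$

*Both statements remain true with $\alpha(D)$ or $\alpha(D)^2$ inserted next to $U(t_0)$.*

*Proof.* By Minkowski's inequality it suffices to consider one packet $\varphi'_{x',\omega'}$. Let $\sigma_1=\max(\sigma,\sigma',|t_0|^{1/2})$. An angular partition of unity at scale $1/\sigma_1$ and (2.5) give
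$$U(t_0)\varphi'_{x',\omega'}=\sum_\nu g_\nu,\qquad|g_\nu(x'+t_0\nu+v)|\lesssim\frac{(\sigma'/\sigma_1)^{n-1}}{(1+|v\cdot\nu|+|v|/\sigma_1)^{N}}.\tag{2.6}$$
There are $O((\sigma_1/\sigma')^{n-1})$ terms, and $|\nu-\omega'|\le1/\sigma'+O(1/\sigma_1)$. The function $(\beta\chi_\omega)(D)g_\nu$ obeys the same bound, and vanishes unless $|\omega-\nu|\lesssim1/\sigma$. Integrating and summing gives $O(\sigma_1^{n-1})$, which proves (a).

For (b), the decay in (2.6) lets us restrict to $|v\cdot\nu|\le K'^2$ and $|v|\le K'\sigma_1$. By (2.2), for some $z=(y,t)\in X$ we have $x'=y+(t-t_0)\nu+v'$ with $v'\in P_\nu(CK')$. Hence
$$x:=x'+t_0\nu+v=y+t\nu+v+v'.$$
If $|t_0|\le4R$, then $\sigma_1\le2\sigma$, and $\nu$ is a witness for $(x,\omega)\in T_{R,K}(z)$. Otherwise $t\approx\sigma_1^2$. Then $t\nu+v=(t+O(K'^2))\nu_1$ for a unit vector $\nu_1$ with $|\nu_1-\nu|\lesssim K'/\sigma_1$, and $\nu_1$ is a witness. ∎

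## 3. Few tiles are shared

Put $\delta=p_*-1=p_*/q_*$.

**Lemma 4.** *Let $Y\subset\{|t|\le2R\}$ be finite. Suppose that every ball of radius $r\in[1,R]$ contains at most $\Theta r\max(1,r/\sigma)$ points of $Y$. Put*
$$m_K(x,\omega)=\#\{z\in Y:x\in\pi_\omega z+P_\omega(K)\}.$$
*Then*
$$\int m_K^{p_*}\,d\mu+\sum_{z\in Y}\int m_K(\pi_\omega z,\omega)^\delta\,d\omega\lesssim K^CR^\varepsilon\Theta^\delta\,\#Y.$$

*Proof.* If $x\in\pi_\omega z+P_\omega(1)$, then $m_{2K}(x,\omega)\ge m_K(\pi_\omega z,\omega)$. So the second term is $O(\int m_{2K}^{p_*}d\mu)$. Covering $P_\omega(2K)$ by translates of $P_\omega(1)$, we reduce to the first term with $K=1$.

Choose Schwartz functions $k_\omega\ge0$ on $\mathbb R^{n+1}$ with $k_\omega\ge1$ on $\{z:\pi_\omega z\in P_\omega(1),\ |t|\le3R\}$ and $\|k_\omega\|_1\lesssim\sigma^{n+1}$. We may take their Fourier supports in
$$|\xi\cdot\omega|\le1,\qquad|\xi-(\xi\cdot\omega)\omega|\le1/\sigma,\qquad|\tau-\xi\cdot\omega|\le1/R.\tag{3.1}$$
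Put $\mathcal Ah(z,\omega)=k_\omega*h(z)$, with target measure $\sigma^{-n-1}dz\,d\omega$. For $h=\sum_{z\in Y}\delta_z$ we have $\|m_1\|_{p_*}\lesssim\|\mathcal Ah\|_{p_*}$.

Let $h_r$ be the Littlewood–Paley piece of $h$ at frequency $1/r$, for dyadic $1\lesssim r\lesssim R$. The last piece, with $r\approx R$, contains all frequencies below $C/R$. The hypothesis gives
$$\|h_r\|_1\lesssim\#Y,\qquad\|h_r\|_\infty\lesssim\Theta r^{-n}\max(1,r/\sigma).$$
We claim that
$$\|\mathcal Ah_r\|_{p_*}\lesssim R^\varepsilon\big(r\min(r,\sigma)^{n-1}\big)^{1/q_*}\|h_r\|_{p_*}.\tag{3.2}$$
Since $\|h_r\|_{p_*}^{p_*}\le\|h_r\|_\infty^\delta\|h_r\|_1$, this proves the lemma.

For the last piece, (3.2) follows by interpolating $\|\mathcal A\|_{1\to1}\lesssim1$ with $\|\mathcal A\|_{2\to2}^2\lesssim\sigma^{n+1}$.

For the other pieces put $\theta_0=\sqrt{r/R}$. Decompose $h_r$ smoothly according to
$$r\big||\tau|-|\xi|\big|\approx\theta^2,\qquad\theta_0\le\theta\lesssim1,$$
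where $\theta/\theta_0$ is dyadic, and $\approx$ is replaced by $\lesssim$ when $\theta=\theta_0$. Decompose further into pieces $h_{\theta,\kappa}$ on which $\xi/|\xi|$ lies in a cap $\kappa$ of radius $\theta$. By (3.1), only $|\xi|\approx1/r$ matters. The dual of (Dec), rescaled, gives
$$\Big(\sum_\kappa\|h_{\theta,\kappa}\|_{p_*}^{p_*}\Big)^{1/p_*}\lesssim R^\varepsilon\theta^{-2/q_*}\|h_r\|_{p_*}.\tag{3.3}$$
For $\theta\approx1$ this is trivial.

Fix a frequency $(\xi,\tau)$ of $h_{\theta,\kappa}$, and suppose that $\omega$ satisfies (3.1). Then
$$r(|\xi|-|\xi\cdot\omega|)=r(|\xi|-|\tau|)+O(\theta_0^2).$$
If $\theta\gg\theta_0$, the angle between the lines $\mathbb R\xi$ and $\mathbb R\omega$ is therefore comparable to $\theta$, and is confined to an interval of length $O(\theta_0^2/\theta)$. If $\theta\approx\theta_0$, the angle is $O(\theta_0)$. In both cases these $\omega$ form a set of measure $O(\theta^{n-3}\theta_0^2)$ within $O(\theta)$ of $\pm\kappa$. The second condition in (3.1), together with $\theta_0\lesssim r/\sigma$, also shows that only $\theta\sigma\lesssim\min(r,\sigma)$ occurs.

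Compose $\mathcal A$ with a slightly enlarged frequency cutoff for $h_{\theta,\kappa}$. The resulting operator has $L^1$ norm $O(\theta^{n-1})$. By Plancherel, its squared $L^2$ norm is
$$O(\sigma^{n+1}\theta^{n-3}\theta_0^2)=O(\sigma^{n-1}\theta^{n-3}r).$$
Since $(n-1)(q_*-2)=4$, the $q_*$-th power of its $L^{p_*}$ norm is $O(\theta^{n+1}\sigma^{n-1}r)$.

For fixed $\theta$, each $\omega$ receives contributions from $O(1)$ caps. Combining this with (3.3) gives the factor $R^\varepsilon(r(\theta\sigma)^{n-1})^{1/q_*}$. Summing over $\theta$ proves (3.2). ∎

**Proposition 5.** *Let $A\subset\mathbb R^{n+1}$ and $B\subset\{|t|\le R\}$ be finite. Suppose that every ball of radius $r\in[1,R]$ contains at most $Kr$ points of $B$. Write $T=T_{R,K}$ and*
$$\mathcal S=\bigcup\{T(a)\cap T(z):a\in A,\ z\in B,\ |a-z|\ge R/K\}.$$
*Then*
$$\mu(\mathcal S)\lesssim K^CR^{-c}\Big(\#B+\sum_{a\in A}(1+|t_a|/R)^{n-1}\Big).$$

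*Proof.* Since $\mu(\mathcal S)\lesssim K^C\#B$, we may assume that $R$ is large and $K\le R^{1/100}$.

*Step 1: a scale for each point.* For $z\in B$, maximize $\#(B\cap Q)/\ell(Q)$ over dyadic cubes $Q\ni z$ with side $\ell(Q)\in[R^{1/20},R^{3/4}]$. Sort the points by a maximizing side $\rho$ and by the dyadic interval $[\Delta,2\Delta)$ containing the maximum. We have $R^{-1/20}\lesssim\Delta\lesssim K$, so there are $O(\log^2R)$ classes. It suffices to treat one class $B'$.

For $z\in B'$, let $w(z)$ be the centre of its $\rho$-cube, and let $Y$ be the set of these centres. Each of these cubes contains between $\Delta\rho$ and $2\Delta\rho$ points of $B$.

By maximality, a ball of radius $r\in[\rho,R^{3/4}]$ contains $O(r/\rho)$ points of $Y$. For $R^{3/4}<r\le R$, it contains $O(Kr/(\Delta\rho))=O(R^{1/10}r/\rho)$ points. If $\rho\le R^{1/4}$, then $r/\sqrt{\rho R}\ge R^{1/8}$ in the latter range. Hence Lemma 4 applies to $\rho^{-1}Y$ at scale $R/\rho$, with
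$$\Theta\approx1\quad\text{if }\rho\le R^{1/4},\qquad\Theta\approx R^{1/10}\quad\text{if }\rho>R^{1/4}.$$
In both cases,
$$\Theta\kappa\lesssim R^{-1/40},\qquad\text{where }\kappa=\frac{\sigma+\rho}{\sigma\sqrt\rho}.\tag{3.4}$$

*Step 2: rich directions.* Put $H=\Theta R^{1/80}$, and let $C_1$ be a large constant. Call $(w,\omega)$ *rich* if
$$\#\{w'\in Y:\pi_\omega(w'-w)\in P_\omega(C_1\sqrt\rho)\}>H.$$
Lemma 4 and Chebyshev's inequality give
$$\sum_{w\in Y}|\{\omega:(w,\omega)\text{ is rich}\}|\lesssim R^{\varepsilon-\delta/80}\#Y.$$
Each $w$ corresponds to at most $2\Delta\rho$ points, and $\Delta\rho\,\#Y\le\#B$. So the tiles $(x,\omega)\in T(z)$ with $z\in B'$ and $(w(z),\omega)$ rich have total measure $O(K^CR^{\varepsilon-\delta/80}\#B)$.

*Step 3: the remaining tiles.* Fix $a\in A$ and put $\tau=R+|t_a|$. Cover the sphere by boundedly overlapping caps of radius $\sigma\sqrt\rho/\tau$. Fix one such cap $V$, with centre $\nu_0$.

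Consider a tile $(x,\omega)\in T(a)$ with witness $\nu\in V$. Suppose that it also lies in $T(z)$, where $z\in B'$, $|a-z|\ge R/K$, and $(w,\omega)$ is not rich for $w=w(z)$.

We have $K\le\sqrt\rho$, $|\omega-\nu_0|\lesssim\sqrt\rho/\sigma$, and $t_a(\nu-\nu_0)\in P_{\nu_0}(\sqrt\rho)$. By (2.2),
$$\pi_{\nu_0}w\in\pi_{\nu_0}a+P_{\nu_0}(C\sqrt\rho).$$
Every other centre $w'$ arising in this way from $(a,V)$ therefore satisfies $\pi_\omega(w'-w)\in P_\omega(C_1\sqrt\rho)$. Since $(w,\omega)$ is not rich, at most $H$ centres arise.

Fix one of them. The shared tile gives
$$|y_a-y_w+(t_a-t_w)\nu|\lesssim K\sigma+\rho.$$
As $|a-w|\gtrsim R/K\gg K\sigma+\rho$, this forces $|t_a-t_w|\gtrsim R/K$. Since $|t_w|\le2R$, we get $|t_a-t_w|\gtrsim\tau/K$. Thus $\nu$ lies in a cap of radius $CK^2(\sigma+\rho)/\tau$, which is $CK^2\kappa$ times the radius of $V$.

Sum over $w$ and $V$. By (3.4), these caps have total measure $O(H(K^2\kappa)^{n-1})=O(K^CR^{-1/80})$. Apply (2.3) and sum over $a$. ∎

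## 4. Orthogonality across all scales

Call a half-open dyadic cube $Q\subset\mathbb R^{n+1}$ *admissible* if $\ell(Q)\ge1$ and $Q\subset\{t\ge\ell(Q)\}$. A finite set $E\subset\mathbb Z^n\times\mathbb N$ is *$u$-sparse* if $\#(E\cap Q)\le u\ell(Q)$ for every admissible $Q$.

Let $\eta=\eta(n)>0$ be a small number, fixed in the proof below. Let $R_0$ be a large power of two. Define $R_{l+1}$ to be the power of two in $[R_l^{1+\eta/2},2R_l^{1+\eta/2})$, and put $K_l=R_l^\eta$. Write $\sigma_l$, $W_l$ and $T_l=T_{R_l,K_l}$ for the objects at scale $R_l$.

Let $\mathcal G_l$ be the dyadic grid of side $R_l$, translated by a vector independent of $l$. Split $E\subset\{t\ge R_0\}$ into blocks $E_k=E\cap\{R_k\le t<R_{k+1}\}$. We call $E$ *separated* if, whenever $l\le k$, points of $E_k$ in different cubes of $\mathcal G_l$ are at distance at least $R_{l+1}/K_{l+1}$.

The *clusters* of the block $E_k$ are defined as follows.

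- At level $l\le k$, they are the nonempty sets $X=E_k\cap Q$ with $Q\in\mathcal G_l$. Let $t_X$ be the time coordinate of some point of $X$.
- At level $k+1$, there is the single cluster $X=E_k$, with $t_X=0$.

For a cluster $X$ of level $l$ put
$$T_X=T_l(X-t_X),\qquad S_Xb=\alpha(D)U(t_X)W_l^*b.$$

**Proposition 6.** *There is $\gamma=\gamma(n)>0$ with the following property. Let $E\subset\{t\ge R_0\}$ be $K_0$-sparse and separated. For each cluster $X$ of level $0$, let $b_X$ be supported in $T_X$, and put $\mathcal E=\sum\|b_X\|_2^2$. Then*
$$\sum_XS_Xb_X=G+G',\qquad\|G\|_2^2\lesssim\mathcal E,\qquad\|G'\|_1\lesssim R_0^{-\gamma}(\mathcal E\,M(E))^{1/2}.$$

*Proof.* By homogeneity, assume $\mathcal E=M:=M(E)$.

*Step 1: merging clusters.* We define $b_X$, supported in $T_X$, at all levels by induction. Let $X$ have level $l+1$, and let $X'$ range over the level $l$ clusters contained in it. Write $R=R_{l+1}$ and $K=K_{l+1}$. Put
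$$v_{X'}=W_{l+1}U(t_{X'}-t_X)W_l^*b_{X'},\qquad T_{X'}^+=T_{l+1}(X'-t_X).$$
By (2.4), $S_Xv_{X'}=S_{X'}b_{X'}$ and $\|v_{X'}\|_2\le\|b_{X'}\|_2$.

Let $\mathcal S$ be the set of tiles lying in at least two of the sets $T_{X'}^+$. Define
$$b_X=\sum_{X'}v_{X'}1_{T_{X'}^+\setminus\mathcal S},\qquad e_X=\sum_{X'}v_{X'}-b_X.$$
The summands of $b_X$ have disjoint supports. Hence
$$\sum_{X'}S_{X'}b_{X'}=S_Xb_X+S_Xe_X,\qquad\|b_X\|_2^2\le\sum_{X'}\|b_{X'}\|_2^2.\tag{4.1}$$
The constant in this inequality is exactly one. This is essential, because the number of levels is unbounded.

Since $R/R_l\le K$, sparseness shows that a ball of radius $r\in[1,R]$ contains at most $K^Cr$ points of $X$. By separation, Proposition 5 applies with $A=B=X-t_X$ and $K^C$ in place of $K$. It gives $\mu(\mathcal S)\lesssim K^CR^{-c}\#X$. Lemma 4, applied to $X-t_X$, and Hölder's inequality then give
$$\sum_{X'}\mu(T_{X'}^+\cap\mathcal S)\le\int_{\mathcal S}m_{3K}\,d\mu\lesssim K^CR^{-c}\#X.$$

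By Lemma 3(b), the $L^1$ norm of $v_{X'}$ outside $T_{X'}^+$ is
$$O(K_l^{-N}\|b_{X'}\|_1)=O\big(K_l^{C-N}\|b_{X'}\|_2(\#X')^{1/2}\big).$$
Cauchy–Schwarz therefore gives
$$\|e_X\|_1\lesssim K^CR^{-c}\Big(\#X\sum_{X'}\|b_{X'}\|_2^2\Big)^{1/2}.$$
Also $(R+t_X)^{n-1}\#X\lesssim K^CM(X)$. Summing over the clusters of level $l+1$ in all blocks, and using (4.1), we obtain
$$\sum_{X\text{ of level }l+1}(R+t_X)^{\frac{n-1}2}\|e_X\|_1\lesssim K^CR^{-c}M.\tag{4.2}$$

*Step 2: the top clusters.* Let $b_k$ be the function attached to the top cluster of $E_k$. Then $\sum_k\|b_k\|_2^2\le M$. Now write $R=R_{k+1}$ and $K=K_{k+1}$, and put
$$Z_k=T_{k+1}\Big(\bigcup_{j\ge k+2}E_j\Big).$$
Proposition 5, with $B=E_k$ and $A=\bigcup_{j\ge k+2}E_j$, gives
$$\mu(Z_k\cap T_{k+1}(E_k))\lesssim K^CR^{-c}R^{1-n}M.$$
By Cauchy–Schwarz,
$$\sigma_{k+1}^{n-1}\|b_k1_{Z_k}\|_1\lesssim K^CR^{-c}M.\tag{4.3}$$

The exponents in (4.2) and (4.3) do not depend on $\eta$. We now fix $\eta$ and $\gamma$ so small that $K^CR^{-c}\le R^{-2\gamma}$ in both.

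Let $b_k^\sharp$ be the restriction of $b_k$ to the tiles outside $Z_k$ on which $|b_k|\le\sigma_{k+1}^{n-1}R_{k+1}^\gamma$. Then
$$\sigma_{k+1}^{n-1}\|b_k-b_k^\sharp\|_1\lesssim R_{k+1}^{-2\gamma}M+R_{k+1}^{-\gamma}\|b_k\|_2^2.\tag{4.4}$$
Put $G_k=\alpha(D)W_{k+1}^*b_k^\sharp$ and $G=\sum G_k$. For $l\le j$, iterating (4.1) within the block $E_j$ gives
$$G_j=\sum_{X\text{ of level }l}S_Xb_X-\sum_{X\text{ of level}>l}S_Xe_X-\alpha(D)W_{j+1}^*(b_j-b_j^\sharp).\tag{4.5}$$
Take $l=0$. Then Lemma 3(a), (4.2) and (4.4) give $\|G'\|_1\lesssim R_0^{-\gamma}M$.

*Step 3: different blocks.* We have $\sum\|G_k\|_2^2\le M$, which also controls the inner products of adjacent blocks. For the other blocks,
$$\Big|\Big\langle G_k,\sum_{j\ge k+2}G_j\Big\rangle\Big|\le R_{k+1}^\gamma\,\sigma_{k+1}^{n-1}\Big\|W_{k+1}\alpha(D)\sum_{j\ge k+2}G_j\Big\|_{L^1(Z_k^c)}.$$
Insert (4.5) with $l=k$. To the first sum apply Lemma 3(b), together with $\sum t_X^{(n-1)/2}\|b_X\|_1\lesssim K_k^CM$. To the remaining terms apply Lemma 3(a), (4.2) and (4.4). The right side is then at most a constant times
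$$R_{k+1}^\gamma\Big(K_k^{C-N}M+R_{k+1}^{-2\gamma}M+\sum_{j\ge k+2}R_{j+1}^{-\gamma}\|b_j\|_2^2\Big).$$
For large $N$, the sum over $k$ is $O(M)$. Thus $\|G\|_2^2\lesssim M$. ∎

## 5. The estimate on one cube

From now on $q\in\{q_*,q_n\}$ and $p_0=q'$.

**Proposition 7.** *Let $\varepsilon>0$ be small, $R\ge R(\varepsilon)$ and $L=R^\varepsilon$. Let $X\subset\mathbb Z^{n+1}\cap[-R,R]^{n+1}$, $|c_z|\lesssim1$, $1\le\lambda\le R$ and $\Lambda\ge R^3$. There are a function $b$ supported in $T=T_{R,R^\eta}(X)$ and a set $\Omega^*\subset\mathbb R^n$ such that*
$$\|b\|_2^2\lesssim L^C\lambda^{2-p_0}\#X,\qquad|\Omega^*|\lesssim L^C\lambda^{-p_0}\Lambda^{n-1}\#X,$$
$$\Big\|\Lambda^{\frac{n-1}2}U(\Lambda)\Big(\sum_{z\in X}c_zf_z-\alpha(D)W^*b\Big)\Big\|_{L^1(\mathbb R^n\setminus\Omega^*)}\lesssim L^C\lambda^{1-p_0}\Lambda^{n-1}\#X.$$

*Proof.* Put $g=\sum c_zU(t)\beta(D)\delta_y$ and $b_0=1_TWg$. We have $\sum c_zf_z=\alpha(D)W^*Wg$. By (2.5), $\|Wg-b_0\|_1\lesssim R^{-N}\#X$. By Lemma 3(a), this difference contributes an acceptable error.

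For a function $h$ supported in $T$, put
$$F(y,t)=\zeta(t/R)\,\beta(D)U(-t)W^*h(y),$$
where $\zeta$ is Schwartz, $\zeta\ge1$ on $[-1,1]$, and $\widehat\zeta$ has compact support. Since $F$ has bounded Fourier support,
$$|\langle b_0,h\rangle|\lesssim\sum_{z\in X}|F(z)|\lesssim(\#X)^{1/p_0}\|F\|_q.\tag{5.1}$$
A smooth angular partition splits $F$ into sector pieces $F_\theta$. By (2.5),
$$|F_\theta|\lesssim\int_{|\omega-\omega_\theta|\lesssim1/\sigma}|h|\,\mathsf w_{x,\omega}\,d\mu,\tag{5.2}$$
where, with $v=y+t\omega-x$,
$$\mathsf w_{x,\omega}(y,t)=(1+|v\cdot\omega|+|v|/\sigma+|t|/R)^{-N}.$$
The integral of $\mathsf w$ over the tiles in (5.2) is $O(\sigma^{1-n})$. Its integral in $(y,t)$ is $O(\sigma^{n+1})$.

**The case $q=q_*$.** Hölder's inequality gives
$$\sum\|F_\theta\|_q^q\lesssim\sigma^{n+1-(n-1)(q-1)}\|h\|_q^q=\sigma^{-2}\|h\|_q^q.$$
By (Dec) and (5.1), $\|b_0\|_{p_0}^{p_0}\lesssim L^C\#X$. Take $b=b_01_{\{|b_0|\le\lambda\}}$ and $\Omega^*=\emptyset$, and apply Lemma 3(a) to $b_0-b$.

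**The case $q=q_n$.** All tiles in $T$ have $|x|\le CR$. To each such tile attach the *plate*
$$\mathfrak p=\mathfrak p(x,\omega)=\{(s,\nu)\in\mathbb R\times S^{n-1}:|\nu-\omega|\le2/\sigma,\ |s-x\cdot\nu|\le L\}.$$
All plates have the same measure $|\mathfrak p|\approx L\sigma^{1-n}$. Define
$$\mathfrak Sh(s,\nu)=\Big(|\mathfrak p|^{-1}\int|h|^2\,1_{\mathfrak p(x,\omega)}(s,\nu)\,d\mu\Big)^{1/2},$$
so that $\|\mathfrak Sh\|_2=\|h\|_2$.

*Step 1: a maximal estimate.* Let $\mathcal M$ be the maximal averaging operator over these plates. Then
$$\|\mathcal M\|_{L^r\to L^r}\lesssim L,\qquad2\le r\le\infty.\tag{5.3}$$
To see this, use finitely many rotated charts $\nu=(\upsilon,1)/\sqrt{1+|\upsilon|^2}$, $s'=s\sqrt{1+|\upsilon|^2}$. A plate through $(s_0',\upsilon_0)$ lies in a set of comparable measure of the form
$$|\upsilon-\upsilon_0|\lesssim1/\sigma,\qquad|s'-s_0'-x'\cdot(\upsilon-\upsilon_0)|\lesssim L,$$
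with $|x'|\lesssim R$.

Take polar coordinates about $\upsilon_0$. The average over this set is bounded by an integral, over $e\in S^{n-2}$, of averages over parallelograms in the plane spanned by $e$ and the $s'$-axis. These parallelograms are comparable to rectangles with sides in $[R^{-C},R^C]$. Córdoba's theorem, applied to $O(\log^2R)$ sizes, and Fubini's theorem give (5.3) for $r=2$. Interpolation gives the rest.

*Step 2: we show that*
$$\|F\|_q\lesssim L^C\|\mathfrak Sh\|_q.\tag{5.4}$$
By (SF), (5.2) and Cauchy–Schwarz,
$$\|F\|_q\lesssim L\Big\|\Big(\sigma^{1-n}\int|h|^2\mathsf w_{x,\omega}\,d\mu\Big)^{1/2}\Big\|_q.$$
Let $\Pi_{x,\omega}$ be the region where $|v\cdot\omega|+|v|/\sigma+|t|/R\le L^{1/3}$. For large $N$, Minkowski's inequality bounds the contribution of its complement by $R^{-1}\|h\|_2$. This is $O(\|\mathfrak Sh\|_q)$, because the support of $\mathfrak Sh$ has measure $O(R)$.

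Fix a small constant $c_0$. Cover $\Pi_{x,\omega}$ by $O(L^C)$ boxes
$$\Pi^i_{x,\omega}=z_i+\{z:|\pi_\omega z\cdot\omega|\le c_0,\ |\pi_\omega z|\le c_0\sigma,\ |t|\le c_0R\},$$
where $z_i=(y_i,t_i)\in\Pi_{x,\omega}$ depends measurably on the tile. It suffices to treat one index $i$. Let $g_{x,\omega}$ be the indicator function of
$$\{(R^3+s)\nu:|\nu-\omega|\le1/\sigma,\ |s-y_i\cdot\nu-t_i|\le c_0\}.$$
The identity $y\cdot\nu+t=\pi_\omega z\cdot\nu+t(1-\omega\cdot\nu)$ shows that these pairs $(s,\nu)$ lie in $\mathfrak p(x,\omega)$. It also shows that $|s-y\cdot\nu-t|\le4c_0$ for all $(y,t)\in\Pi^i_{x,\omega}$.

For these points, $|y|^2/R^3=o(1)$ as $R\to\infty$. Stationary phase therefore gives
$$[U(R^3+t)\beta(D)\delta_y]((R^3+s)\nu)=R^{-\frac{3(n-1)}2}\big(\Psi(s-y\cdot\nu-t)+o(1)\big).$$
Here $\Psi(s)$ is a nonzero multiple of $\int_0^\infty\beta(\varrho)\varrho^{(n-1)/2}e^{is\varrho}d\varrho$, so $\Psi(0)\ne0$. For small $c_0$ it follows that
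$$|\beta(D)U(-R^3-t)g_{x,\omega}(y)|\gtrsim R^{\frac{3(n-1)}2}\sigma^{1-n}\qquad\text{on }\Pi^i_{x,\omega}.$$

By the Marcinkiewicz–Zygmund theorem, (LS) holds for $L^2(\mu)$-valued functions. Apply it, at times comparable to $R^3$, to the family $h(x,\omega)g_{x,\omega}$. In polar coordinates, the $L^q(L^2(\mu))$ norm of this family is $O(R^{3(n-1)/q}|\mathfrak p|^{1/2}\|\mathfrak Sh\|_q)$. The powers $R^{3(n-1)/2}$ cancel, leaving
$$\sigma^{1-n}\Big\|\Big(\int|h|^21_{\Pi^i_{x,\omega}}d\mu\Big)^{1/2}\Big\|_q\lesssim L^3|\mathfrak p|^{1/2}\|\mathfrak Sh\|_q.$$
Since $|\mathfrak p|\approx L\sigma^{1-n}$, this proves (5.4).

*Step 3: duality.* Let $\Phi(s,\nu;x,\omega)$ have norm one in $L^q(ds\,d\nu;L^2(\mu))$, and put
$$h(x,\omega)=1_T\,|\mathfrak p|^{-1/2}\int_{\mathfrak p(x,\omega)}\Phi\,ds\,d\nu.$$
The norm $\|\mathfrak Sb_0\|_{p_0}$ is the supremum of $|\langle b_0,h\rangle|$ over such $\Phi$. We have $|h|^2\le\int_{\mathfrak p}|\Phi|^2$. So for every $\phi\ge0$,
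$$\int(\mathfrak Sh)^2\phi\le\int\|\Phi(s,\nu;\cdot)\|_{L^2(\mu)}^2\,\mathcal M\phi\,ds\,d\nu\le\|\mathcal M\phi\|_{(q/2)'}.$$
Since $(q/2)'=n\ge2$, (5.3) gives $\|\mathfrak Sh\|_q\lesssim L$. With (5.1) and (5.4), we conclude that
$$\|\mathfrak Sb_0\|_{p_0}^{p_0}\lesssim L^C\#X.\tag{5.5}$$

*Step 4: the decomposition.* Put $\Omega=\{\mathfrak Sb_0>\lambda\}$. Let $b$ be the restriction of $b_0$ to the tiles with $|\mathfrak p\cap\Omega|\le|\mathfrak p|/2$. Then
$$\|b\|_2^2\le2\int_{\Omega^c}(\mathfrak Sb_0)^2\lesssim L^C\lambda^{2-p_0}\#X.$$
The plates of the remaining tiles lie in $\{\mathcal M1_\Omega>1/2\}$. Let $\Omega^*$ be the image of this set under $(s,\nu)\mapsto(\Lambda+s)\nu$. Since $|s|\lesssim R$, the bound for $|\Omega^*|$ follows from (5.3) and (5.5).

Finally, apply (2.6) with $\sigma_1=\Lambda^{1/2}$. Apart from an $L^1$ error $O(L^{-N}\Lambda^{(n-1)/2})$, the function $\alpha(D)U(\Lambda)\varphi_{x,\omega}$ lives on points $x+\Lambda\nu_1+v$ with
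$$|\nu_1-\omega|\le\sigma^{-1}+O(\Lambda^{-1/2}),\qquad|v\cdot\nu_1|\le L^{1/2},\qquad|v|\le L^{1/4}\Lambda^{1/2}.$$
Such a point equals $(\Lambda+s)\nu$ with $|\nu-\nu_1|\lesssim L^{1/4}\Lambda^{-1/2}$ and $s=x\cdot\nu+O(L^{1/2})$. Hence $(s,\nu)\in\mathfrak p(x,\omega)$.

Since $\|b_0\|_1\lesssim\#X$, the contribution of $b_0-b$ outside $\Omega^*$ is $O(L^{-N}\Lambda^{n-1}\#X)$. This is acceptable because $\lambda\le R$. ∎

## 6. Proof of Theorem 1

**Proposition 8.** *Let $E$ be $u$-sparse, $|c_z|\le1$ and $u,\lambda\ge1$. For every $\varepsilon>0$,*
$$\Big|\Big\{\Big|\sum_{z\in E}c_zF_z\Big|>\lambda\Big\}\Big|\lesssim(u\lambda)^\varepsilon\lambda^{-p_0}M(E).$$

*Proof.* Choose a power of two $R_0\approx C_\varepsilon(u\lambda)^A$. Here $A=A(n)$ is so large that $K_0\ge u$ and $R_0^{\min(\gamma,\eta/2)}\ge\lambda$. Put $L=R_0^\varepsilon$ and $M=M(E)$. Since $\varepsilon$ is arbitrary, it suffices to obtain the bound $L^C\lambda^{-p_0}M$. We split $E$ into three parts.

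*Small radii.* The operators $U(s)\beta(D)$, $|s|\le1$, have uniformly Schwartz kernels. So the left side of (LS), with $\alpha$ in place of $\beta$, can be sampled at lattice points. By duality,
$$\Big\|\sum_{t\approx R}c_zF_z\Big\|_{p_0}^{p_0}\lesssim R^{n-1+\varepsilon}\sum_{t\approx R}|c_z|^{p_0}.$$
Summing over dyadic $R\lesssim R_0^3$ handles the points with $t<R_0^3$.

*Points near grid boundaries.* Translate the grids by a vector chosen uniformly in a cube of the largest relevant scale. A given point lies within $R_{l+1}/K_{l+1}$ of the boundary of its $\mathcal G_l$-cube with probability $O(R_l^{-\eta/2})$.

Hence, for some translation, deleting points of total mass $O(R_0^{-\eta/2}M)$ leaves a separated set. By (2.1), the deleted points contribute $O(M/\lambda)$ in $L^1$. This is acceptable since $p_0<2$.

*The remaining points.* For each cluster $X$ of level $0$,
$$\sum_{z\in X}c_zF_z=t_X^{\frac{n-1}2}U(t_X)\sum_{z\in X}c_z(t/t_X)^{\frac{n-1}2}f_{z-(0,t_X)}.$$
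After a spatial translation, apply Proposition 7 with $R=R_0$ and $\Lambda=t_X$. The exceptional sets have total measure $O(L^C\lambda^{-p_0}M)$. Outside them, the errors have total $L^1$ norm $O(L^C\lambda^{1-p_0}M)$.

The main terms sum to $\sum S_Xb_X$, where $b_X=t_X^{(n-1)/2}b$ and $\sum\|b_X\|_2^2\lesssim L^C\lambda^{2-p_0}M$. Proposition 6 writes this sum as $G+G'$, with
$$\|G\|_2^2\lesssim L^C\lambda^{2-p_0}M,\qquad\|G'\|_1\lesssim L^CR_0^{-\gamma}\lambda^{1-p_0/2}M\le L^C\lambda^{1-p_0}M.$$
Chebyshev's inequality completes the proof. ∎

### Removing sparseness

Let $E\subset\mathbb Z^n\times\mathbb N$ be any finite set. Let $|c_z|\le1$, $M=M(E)$ and $1<p<p_0$.

For dyadic $u\ge1$, let $E(u)$ consist of those $z\in E$ for which the maximum of $\#(E\cap Q)/\ell(Q)$ over admissible $Q\ni z$ lies in $[u,2u)$. These sets partition $E$, and $E(u)$ is $2u$-sparse. Put $H_u=\sum_{z\in E(u)}c_zF_z$.

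The set $E(u)$ is covered by disjoint admissible cubes $Q$ with $\#(E\cap Q)\ge u\ell(Q)$. Let $(y_Q,t_Q)$ be the centre of such a cube. The shell
$$\{x:||x-y_Q|-t_Q|\le Cu^{1/(2n)}\ell(Q)\}$$
has measure $O(u^{1/2}\ell(Q)t_Q^{n-1})=O(u^{-1/2}M(E\cap Q))$. By (2.1), the $L^1$ norm of $H_u$ outside these shells is $O(u^{-1}M)$. Together with Proposition 8, this gives
$$|\{|H_u|>\lambda\}|\lesssim M\cdot\begin{cases}u^{-1/2}\lambda^{-1},&0<\lambda\le1,\\[2pt]\min(u^{-1/2},\,u^\varepsilon\lambda^{\varepsilon-p_0}),&\lambda\ge1.\end{cases}$$

Fix $\vartheta\in(p/p_0,1)$. Bound the minimum by $u^{-(1-\vartheta)/2}(u^\varepsilon\lambda^{\varepsilon-p_0})^\vartheta$, and take $\varepsilon$ small. Integrating against $\lambda^{p-1}d\lambda$ gives $\|H_u\|_p^p\lesssim u^{-(1-\vartheta)/4}M$. Summing over $u$,
$$\Big\|\sum_{z\in E}c_zF_z\Big\|_p\lesssim M(E)^{1/p}.$$
This is a restricted type estimate for every $p\in(1,p_0)$. Real interpolation gives, in the same range and for arbitrary coefficients,
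$$\Big\|\sum_zc_zF_z\Big\|_p^p\lesssim\sum_z|c_z|^pt^{n-1}.\tag{6.1}$$

The function on the left of (1.1), with the plus sign, equals
$$\int_{[0,1)^{n+1}}U(t_0)\beta(D)\sum_z(1+t_0/t)^{\frac{n-1}2}h(y+y_0,t+t_0)\,F_z(\cdot-y_0)\,dy_0\,dt_0.$$
The operators $U(t_0)\beta(D)$ are uniformly bounded on $L^p$. Minkowski's inequality, (6.1) and Hölder's inequality prove (1.1). Complex conjugation gives the other sign. ∎

## 7. Proof of Corollary 2

Part (c) is the dual of (1.1) restricted to $R\le t\le2R$, after rescaling.

For (a) and (b), let $\varsigma_r$ be surface measure on the sphere of radius $r$. Let $\psi\in C_c^\infty$ be the radial function fixed in [HNS2], whose Fourier transform vanishes to order greater than $n$ at the origin. Hypothesis $\mathrm{Sph}(p,n)$ of that paper is the inequality
$$\Big\|\int_1^\infty\psi*\varsigma_r*h(\cdot,r)\,dr\Big\|_p^p\lesssim\int_0^\infty\|h(\cdot,r)\|_p^p\,r^{n-1}dr.\tag{7.1}$$
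By [HNS2, §1], if (7.1) holds at some $p_1<2n/(n+1)$, then the first assertion of (a) and the cone assertion of (b) hold for all $1<p<p_1$. So we verify (7.1).

For $r\ge1$, the asymptotics of Bessel functions give
$$\alpha(\xi)\widehat{\varsigma_r}(\xi)=r^{\frac{n-1}2}\alpha(\xi)\sum_\pm e^{\pm ir|\xi|}m_\pm(r,\xi),$$
where $m_\pm(r,\cdot)$ is bounded in $C_c^\infty$. Apply (1.1) to $m_\pm(r,D)h(\cdot,r)$. This proves (7.1) with $\alpha(D)$ in place of convolution with $\psi$. By Hölder's inequality, the integral may be extended to $0<r<\infty$.

By scaling, the corresponding operator with $\alpha(2^{-j}D)$ has norm $O(2^{-jn/p'})$. Moreover,
$$\|\beta(2^{-j}D)\psi\|_1\lesssim\min(2^{jn},2^{-j}).$$
Summing over $j\in\mathbb Z$ proves (7.1).

For the second assertion of (a), take $\widehat\phi=\beta$. Only $t\approx1$ contributes to the supremum. Each term is $O(\|\check m\|_{L^{p,s}})$, and $t=1$ gives exactly that norm.

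Finally, remove a smooth piece near the origin from $(1-|\xi|^2)_+^{\delta(p)}$. The remaining multiplier is supported in $\{1/2\le|\xi|\le2\}$. Its kernel is $O((1+|x|)^{-n/p})$, and so lies in $L^{p,\infty}$. Part (a) with $s=\infty$ completes the proof of (b). ∎

## References

[BD] J. Bourgain and C. Demeter, *The proof of the $\ell^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[Cl] L. Cladek, *Radial Fourier multipliers in $\mathbb R^3$ and $\mathbb R^4$*, Anal. PDE 11 (2018); arXiv:1610.03201.

[Co] A. Córdoba, *The Kakeya maximal function and the spherical summation multipliers*, Amer. J. Math. 99 (1977).

[GS] G. Garrigós and A. Seeger, *Characterizations of Hankel multipliers*, Math. Ann. 342 (2008); arXiv:0708.2828.

[GWZ] L. Guth, H. Wang and R. Zhang, *A sharp square function estimate for the cone in $\mathbb R^3$*, Ann. of Math. 192 (2020).

[HNS1] Y. Heo, F. Nazarov and A. Seeger, *Radial Fourier multipliers in high dimensions*, Acta Math. 206 (2011); arXiv:0902.0943.

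[HNS2] Y. Heo, F. Nazarov and A. Seeger, *On radial and conical Fourier multipliers*, J. Geom. Anal. 21 (2011); arXiv:1001.2789.

[MO] D. Maldague and A. Ortiz, *Tangency counting for well-spaced circles*, arXiv:2504.14118.

[O] OpenAI, manuscript on the Euclidean local smoothing conjecture, October 25, 2026.

[ST] A. Sikora and T. Tao, *Bochner–Riesz summability for analytic functions on the $m$-complex unit sphere and for cylindrically symmetric functions on $\mathbb R^{n-1}\times\mathbb R$*, arXiv:math/0207225.

[Ta] T. Tao, *The Bochner–Riesz conjecture implies the restriction conjecture*, Duke Math. J. 96 (1999).

[Te] F. Temur, *The square function estimates for cones in arbitrary dimensions and elliptic quadrics*, arXiv:2611.07085.

[W] X. Wang, *OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective*, arXiv:2611.30274.
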